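\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}

\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\sW}{{\mathsf W}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Kleinian groups and property (T)]{A Kleinian group with the profinite completion of a Kazhdan group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated discrete subgroup of $\SO(2m,1)$ whose profinite completion is isomorphic to that of a cocompact lattice in $\SO(m+1,m)$. Thus a real hyperbolic manifold group can have the same finite quotients as an infinite group with property (T). The example is a subgroup of infinite index in an arithmetic group with the congruence subgroup property, and the inclusion induces an isomorphism of profinite completions.
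\end{abstract}
\maketitle

\section{Introduction}
A property of finitely generated residually finite groups is \emph{profinite} if it can be read off from the profinite completion. Answering a question of Kassabov, Aka \cite{Aka} showed that Kazhdan's property (T) is not profinite. The same is now known for amenability \cite{KS}, for property FA \cite{CLRS} and for many other fixed point properties \cite{FF}.

Both of Aka's groups are irreducible lattices of higher rank. The one without (T) lies in $\Spin(1,n)\times\Spin(1,n)$ and is dense in each factor. One could still hope that the finite quotients distinguish higher rank lattices from groups which act \emph{properly} on one real hyperbolic space. For instance, an infinite finitely generated discrete subgroup of $\SO(3,1)$ has a finite-index subgroup which maps onto $\bZ$ \cite{Ag}, and this is visible in its profinite completion. We show that there is no such distinction in high dimensions.

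\begin{thm}\label{main}
There is an integer $m_0$ with the following property. Let $D>1$ be square-free, $k=\bQ(\sqrt D)\subset\bR$, and $\cO_k$ the ring of integers of $k$. Let $m\ge m_0$ be divisible by $4$, put $n=2m$, and let
$$f_\pm=x_1^2+\dots+x_m^2+\sqrt D\,(y_1^2+\dots+y_m^2)\pm t^2.$$
Then there are finite-index subgroups $\Gamma_0<\SO(f_-,\cO_k)$ and $\Delta<\SO(f_+,\cO_k)$, and a finitely generated subgroup $\Lambda<\Gamma_0$, such that:
\begin{enumerate}
\item $\Lambda$ is torsion-free and discrete in $\SO(f_-,\bR)=\SO(n,1)$;
\item the inclusion $\Lambda\to\Gamma_0$ induces an isomorphism $\wh\Lambda\to\wh{\Gamma_0}$;
\item $\wh\Lambda\cong\wh\Delta$, and $\Delta$ is a cocompact lattice in $\SO(m+1,m)$. In particular, $\Delta$ has property (T).
\end{enumerate}
\end{thm}

Finite-index subgroups of $\Delta$ have finite abelianization, and this is a profinite property. So the manifold $\Lambda\backslash\bH^n$ gives:

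\begin{cor}
There is a complete real hyperbolic manifold with infinite, finitely generated fundamental group, all of whose finite covers have first Betti number zero.
\end{cor}

The group $\Gamma_0$ is an irreducible lattice in $\SO(n,1)\times\SO(m,m+1)$ with the congruence subgroup property. It is not discrete in the first factor, so $\Lambda$ has infinite index in it. Hence $\Gamma_0$ is not \emph{Grothendieck rigid}: the inclusion of a proper finitely generated subgroup induces an isomorphism of profinite completions. Platonov and Tavgen$'$ \cite[Problem 2]{PT} asked whether this can happen for an arithmetic group with the congruence subgroup property. The question is recorded as open in \cite{BK} and \cite{MS}, where profinite rigidity problems for higher rank lattices are reduced to it.

The closest earlier examples are the fibre products of Platonov--Tavgen$'$ \cite{PT}, Bass--Lubotzky \cite{BL} and Bridson--Grunewald \cite{BG}. They depend on an infinite quotient of the ambient group which has no finite quotients, and $\Gamma_0$ has no such quotient. We therefore apply their idea to small subgroups. A version of the Rips construction \cite{Ri} gives a convex cocompact group $H$ which maps, with finitely generated kernel, onto a group $Q$ without finite quotients. We present the arithmetic group so that each relation is a closed chain of translates of the convex hull of $H$, in general position. The group is not discrete because all these chains crowd around the same places. We pull the chains apart, by attaching them at distant places of a covering space governed by $Q$. Finite quotients cannot detect this change, and the resulting group is discrete.

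Section 2 contains the construction of $Q$ and $H$, and some lemmas on orthogonal groups and convex sets. Theorem \ref{main} is proved in \S3. Its last step, the passage from $f_-$ to $f_+$, is the argument of \cite{Aka}.

\section{Preliminaries}
\subsection{Profinite completions and a group without finite quotients}
``Without finite quotients'' means without non-trivial finite quotients.

\begin{lem}\label{PT}
Let $1\to K\to G\to Q\to1$ be an exact sequence of finitely generated groups, where $Q$ has no finite quotients and $H_2(Q,\bZ)=0$. If $K\le N\le G$ and $N/K$ has no finite quotients, then $\wh N\to\wh G$ is an isomorphism.
\end{lem}
\begin{proof}
For $N=K$ see \cite{PT} or \cite[\S5]{BG}. The general case follows because $\wh K\to\wh N$ is onto.
\end{proof}

By \cite[Theorem A]{Br} there is a finitely presented acyclic group $Q$ without finite quotients which contains every finitely presented group. Let $P_0,P_1$ be two copies of an infinite finitely presented group without finite quotients, and let
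$$B=P_0*P_1*\langle u\rangle,\qquad \langle u\rangle\cong\bZ.$$

\begin{lem}\label{Q}
There is an embedding $B<Q$ with the following property. For every finitely generated $C<B$ and every finite $\Omega\subset Q\smallsetminus B$, there is a finitely generated $C^+<Q$ without finite quotients such that $C^+\cap B=C$ and $C^+\cap B\Omega=\emptyset$.
\end{lem}
\begin{proof}
Start with any embedding of $B$ in $Q$. For each finite subset of $B$, generating a subgroup $C$, amalgamate countably many copies of $Q$ with $B$ along $C$. The resulting tree product is recursively presented. By Higman's embedding theorem it embeds in $Q$, and we restrict this embedding to $B$.

Each copy attached along $C$ meets $B$ in $C$. If $c,c'\notin B$ lie in different copies, then $c'c^{-1}\notin B$ by the normal form theorem. So a coset $Bw\ne B$ meets at most one copy, and all but finitely many copies will do.
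\end{proof}

\subsection{A Rips construction in hyperbolic space}
A quadratic space $U$ is \emph{Lorentzian} if it has signature $(\dim U-1,1)$. We write $\bH(U)$ for its hyperbolic space, $\partial U$ for the boundary sphere, and $\partial F$ for the limit set of a discrete group $F$.

The proof below uses a negatively curved Rips complex in the spirit of Wise \cite{Wi}. Separability is used to relate it to a Coxeter group, as in the work of Haglund \cite{Ha}. For related convex cocompact representations see \cite{Ka}.

\begin{prop}\label{rips}
There are a rational Lorentzian space $V$, rational Lorentzian subspaces $W_0,W_1$ of dimension at least $5$ with $W_0\cap W_1=0$, a torsion-free convex cocompact group $H<\mathrm O(V)$ preserving a lattice, and an epimorphism $q:H\to Q$ with finitely generated kernel, such that the stabilizers $F_i$ of $W_i$ in $H$ satisfy:
\begin{enumerate}
\item[(a)] $F_i$ acts trivially on $W_i^\perp$, and $q(F_i)=P_i$;
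\item[(b)] $J=\langle F_0,F_1\rangle$ equals $F_0*F_1$, it is free of finite rank, and its finitely generated subgroups are quasiconvex and separable in $H$;
\item[(c)] $\partial F_0\cap h\partial F_1=\emptyset$ for all $h\in H$.
\end{enumerate}
\end{prop}
These properties pass to finite-index subgroups of $H$, because $Q$ and $P_i$ have no finite quotients.

\begin{proof}
\emph{Step 1: a complex of octagons.} Take a finite presentation of $Q$ whose relators are positive words of length $2$ or $3$, and whose generators include generating sets of $P_0$ and $P_1$. We define a group $G$ whose generators are coloured red or blue.

Take several red and several blue copies of each generator of $Q$. Take enough of them to spell all the relators with alternating colours, using no copy twice, and to choose disjoint sets $\Xi_0,\Xi_1$ of at least five red copies which generate $P_0,P_1$. Add red generators $a_1,\dots,a_r$ and blue generators $b_1,\dots,b_r$. Consider the following words, where $x$ is a red copy and $y$ a blue copy:
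\begin{itemize}
\item the spelled relators of $Q$;
\item $xy^{-1}$ and $x^{-1}y$, whenever $x,y$ are copies of the same generator;
\item all $x^{\pm1}b_jx^{\mp1}$ and $y^{\pm1}a_jy^{\mp1}$.
\end{itemize}
Complete each of these words to a relator of length $8$ with alternating colours, by appending new generators. For each new generator $c$, add a relator $cw_c$ of length $8$ with alternating colours, where $w_c$ is a positive word in the $a_j,b_j$.

We need $O(r)$ words $w_c$. For large $r$ they can be cut disjointly from an Euler circuit, of length $2r^2$, in the complete bipartite digraph on the $a_j,b_j$. Then no cyclic subword of length two occurs twice among the relators and their inverses.

The subgroup $K=\langle a_j,b_j\rangle$ contains the new generators, and hence all the listed words. It is normal. For example, $xa_jx^{-1}$ is the conjugate of $ya_jy^{-1}$ by $xy^{-1}$, and the other cases are similar. Clearly $G/K=Q$. Let $q$ be the quotient map.

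The link of the presentation complex is a simple bipartite graph. So its universal cover $Y$, made of regular right-angled hyperbolic octagons, is CAT($-1$). Subdividing the octagons gives a CAT(0) square complex. Thus $G$ is torsion-free, hyperbolic and cubulated. Its quasiconvex subgroups are separable \cite{Ag,HW}, and so are products of two quasiconvex subgroups \cite{Mi}.

\emph{Step 2: strands.} Consider the equivalence relation on edges of $Y$ generated by having the same colour and lying in a common octagon. Call its classes \emph{strands}. The \emph{carrier} of a strand is the union of the octagons containing its edges.

Develop a tree of octagons by gluing along the edges of a strand. It maps to $Y$ by a local isometry, since the link of each vertex maps onto the star of a vertex in a graph of girth at least $4$. So the carrier is such a tree, and it is convex. Each of its vertices lies on exactly one edge of the strand, and its remaining edges have the opposite colour. In particular, stabilizers of strands are quasiconvex. Connected one-coloured subgraphs of $Y$ are convex trees. From convexity we get:
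\begin{itemize}
\item[(S1)] A strand has at most one edge touching a given connected subgraph of its own colour.
\item[(S2)] If the first and third edges of a reduced path of length $3$ lie in one strand, then the path lies in an octagon.
\end{itemize}

\emph{Step 3: labels.} The elements of $G$ carrying one strand to another form a coset of a strand stabilizer, or the empty set. By separability there is a finite-index normal subgroup $G_1<G$ such that two $G_1$-equivalent strands which contain edges of one path of length $4$ are equal.

Let $F_i=\langle\Xi_i\rangle\cap G_1$ and $J=\langle F_0,F_1\rangle$. The red generators freely generate a quasiconvex subgroup, so $J=F_0*F_1$. Let $T_i\subset Y$ be the Cayley tree of $\langle\Xi_i\rangle$ through the base vertex, and let $T=J(T_0\cup T_1)$. There are finitely many $J$-orbits of red edges touching $T$. By (S1), edges in different orbits have $J$-inequivalent strands. By separability of double cosets, these strands remain inequivalent under a finite-index subgroup $H$ with $J\le H\le G_1$.

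\emph{Label} each edge of $Y$ by the $H$-orbit of its strand, and let $L_i$ be the set of labels on $T_i$. Then $|L_i|\ge5$ and $L_0\cap L_1=\emptyset$. Moreover, an edge which touches $T_i$ and has its label in $L_i$ belongs to $T_i$.

\emph{Step 4: a Coxeter group.} Let $\sW$ be the Coxeter group on the set of labels, where two distinct labels have exponent $3$ if they have the same colour and $4$ otherwise. Reading labels along paths defines a homomorphism $H\to\sW$ and an equivariant map from $Y^{(1)}$ to the Cayley graph of $\sW$.

Consider the word read along a geodesic of $Y^{(1)}$. By the choice of $G_1$ and (S1), it has no subword $ss$. By (S2), a subword $sts$ is read along an octagon. Two consecutive edges lie in at most one octagon. Hence every available braid move replaces one half of an octagon by the other half, and produces another geodesic. By Tits' solution of the word problem, the word is reduced. So $Y^{(1)}$ embeds isometrically in the Cayley graph, and it contains every geodesic between two of its vertices. Therefore $H$ is an undistorted subgroup of $\sW$. Step 3 shows that $H\cap\sW_{L_i}=F_i$, where $\sW_I$ is the subgroup generated by $I$.

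Let $V$ have a basis of roots $\alpha_s$ indexed by the labels. Red roots have norm $2$ and blue roots have norm $4$. Distinct roots have product $-1$ if both are red, and $-2$ otherwise. The form is positive definite on the vectors whose red coordinates and whose blue coordinates both sum to zero. On the orthogonal plane its determinant is negative. So $V$ is Lorentzian. The group $\sW$ preserves the root lattice and acts on $\bH(V)$ as a discrete reflection group, with a finite-sided chamber \cite{Vi}.

Let $W_i$ be the span of the $\alpha_s$ with $s\in L_i$. It is Lorentzian, and $\sum_{s\in L_i}\alpha_s$ represents an interior point of the chamber. Any other simple root projects to a non-zero multiple of this vector, so its mirror misses $\bH(W_i)$. Hence the chamber of $\sW_{L_i}$ in $\bH(W_i)$ lies in the chamber of $\sW$. It follows that the stabilizer of $W_i$ in $\sW$ is $\sW_{L_i}$, and its stabilizer in $H$ is $F_i$.

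\emph{Step 5: convex cocompactness.} An undistorted subgroup of a geometrically finite group is geometrically finite \cite{Hr}. It remains to exclude a parabolic $h\in H$. The stabilizer of its fixed point $\xi$ would be $w\sW_Iw^{-1}$, where $I$ has a singular positive semidefinite Gram matrix. So $I$ consists of three labels of one colour.

Let $p$ be the shortest element of $w\sW_I$. The finitely many mirrors separating $1$ from $p$ miss $\xi$. So for large $j$ they do not separate $h^j$ from $w\sW_I$. The path $1\to p\to h^jp\to h^j$, made of three geodesics, then crosses no mirror twice. It is therefore a geodesic, and lies in $Y$. Its middle part is long, one-coloured, and carries only three labels. Two of any four consecutive edges there lie in one strand, contradicting (S1).

Assertions (a) and (b) are now clear. Assertion (c) holds because the convex trees $T_0$ and $hT_1$ have no common edge.
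\end{proof}

\subsection{Quadratic forms and groups of rotations}
Let $v=\dim V$ and $m_0=15v$, and keep the notation of Theorem \ref{main}. By the Hasse--Minkowski theorem, $V$ embeds in the rational form $x_1^2+\dots+x_m^2-t^2$. We extend scalars, regard $V$ as a subspace of $(k^{n+1},f_-)$, and let $H$ act trivially on $V^\perp$. Geometric terms refer to the given embedding $k\subset\bR$. Let $\Gamma_1$ be the intersection of $\SO(f_-,\cO_k)$ with the identity component of $\SO(n,1)$.

Call $z\in\Gamma_1$ \emph{small} if $z-1$ has rank at most $3$. Let $U$ be a Lorentzian $k$-subspace with $\dim U\le2v$. Write $\SO(U^\perp)$ for the compact group of real rotations fixing $U$ pointwise, and $Z(U)$ for the subgroup generated by its small elements.

At the other real place of $k$, the space $U^\perp$ has Witt index at least $m-2v$. So $\Gamma_1\cap\SO(U^\perp)$ is a lattice in a simple group of higher rank. Its normal subgroup $Z(U)$ is infinite, as one sees from a ternary subspace which is indefinite at that place. By the normal subgroup theorem \cite{Ma}, $Z(U)$ has finite index in this lattice. Thus $Z(U)$ is generated by finitely many small elements, and it is dense in $\SO(U^\perp)$. Put
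$$Z_i=Z(W_i),\qquad \Gamma=\langle Z_0,Z_1\rangle .$$
Note that $Z_i$ commutes with $F_i$.

\begin{lem}
The group $\Gamma$ has finite index in $\Gamma_1$.
\end{lem}
\begin{proof}
By Meyer's theorem, $W_0$ contains a rational isotropic vector $\nu$. Identify $\partial\bH^n\smallsetminus\{\nu\}$ with Euclidean space. Since $W_0\cap(W_1+k\nu)=k\nu$, the spaces $W_0$ and $W_1+k\nu$ define disjoint affine subspaces whose directions meet trivially.

A linear rotation which fixes both directions can be performed about either affine subspace. The two results differ by a translation, which is non-trivial in general. For the rotations in a suitable arithmetic group, the two results lie in $Z_0$ and in $Z(W_1+k\nu)\le Z_1$. So the group of translations in $\Gamma$ is non-trivial.

Its $\bQ$-span is invariant under the linear parts of $Z_0$ and $Z(W_1+k\nu)$. By Borel density, these generate a Zariski dense subgroup of the Weil restriction of $\SO(\nu^\perp/k\nu)$. So the span is all of $\nu^\perp/k\nu$. Thus $\Gamma$ contains a finite-index subgroup of the group of all translations in $\Gamma_1$ at $\nu$. The same holds at an isotropic vector of $W_1$. In an irreducible arithmetic lattice of real rank at least two, arithmetic subgroups of the unipotent radicals of two opposite minimal parabolic $k$-subgroups generate a subgroup of finite index \cite{Ve}. This proves the lemma.
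\end{proof}

We replace $H$ by $H\cap\Gamma$. Fix $o\in\bH(V)$ and let $X$ be the closed convex hull of $Ho$. Since $W_i$ is rational and $H$ preserves a lattice, the $H$-translates of $\bH(W_i)$ form a locally finite family. Consequently:
\begin{equation}\label{near}
\parbox{0.85\textwidth}{Points of $X$ at bounded distance from $\bH(W_i)$ are at bounded distance from $F_io$. In particular, $\partial H\cap\partial W_i=\partial F_i$.}
\end{equation}

\subsection{Chains in general position}
A \emph{letter of type} $i$ is an element $z\in Z_i$. It is \emph{transverse} if $V\cap zV=W_i$. A \emph{chain} is a sequence $\gamma_0,\dots,\gamma_l$ in $\Gamma$ for which the elements $z_j=\gamma_{j-1}^{-1}\gamma_j$ are letters of alternating types. Its \emph{members} are the spaces $\gamma_jV$. Its \emph{joints} are the spaces $U_j=\gamma_{j-1}W_i=\gamma_jW_i$, where $i$ is the type of $z_j$.

Fix a decomposition $V=W_0\oplus W_1\oplus W_2$. Then $\gamma_jV=U_j\oplus U_{j+1}\oplus\gamma_jW_2$ for $0<j<l$. The \emph{free pieces} of the chain are $U_2,\dots,U_{l-1}$ and $\gamma_1W_2,\dots,\gamma_{l-1}W_2$. Subspaces are \emph{independent modulo} $E$ if their sum with $E$ is direct.

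Since $\SO(U^\perp)$ is transitive on each Grassmannian of $U^\perp$, we have:
\begin{equation}\label{gen}
\parbox{0.85\textwidth}{If $U$ is Lorentzian, $A\cap U=0$ and $\dim A+\dim A'+\dim U\le n$, then $\rho A\cap(A'+U)=0$ for a dense open set of $\rho\in\SO(U^\perp)$.}
\end{equation}
In particular, transversality is a dense open condition.

\begin{lem}\label{chain}
Let $\gamma,\gamma'\in\Gamma$, let $\cE$ be a finite set of subspaces of dimension at most $20v$, and let $O_i\subset\SO(W_i^\perp)$ be dense and open. There is a chain from $\gamma$ to $\gamma'$ of length at least $8$, with prescribed types of its first and last letters, such that its letters of type $i$ are transverse and lie in $O_i$, and any six free pieces are independent modulo each $E\in\cE$.
\end{lem}
\begin{proof}
Add $\gamma V$ and $\gamma'V$ to $\cE$, and include transversality in $O_i$. By inserting trivial letters we find a chain with the required ends, types and length. For $a<b$ and $\rho\in Z(U_a+U_b)$, multiplying $\gamma_a,\dots,\gamma_{b-1}$ on the left by $\rho$ gives another such chain. Call this an $(a,b)$-move. We always take $\rho$ so close to $1$ that the finitely many open conditions already achieved are preserved.

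First we make any three consecutive joints independent. For $1<j<l$ replace $z_j$ by the three letters $z,1,z^{-1}z_j$, with $z$ of the type of $z_j$. This replaces $U_j$ by three joints $U_j,U^*,U_j$. By \eqref{gen} we may take $U^*\cap(U_{j-1}+U_j+U_{j+1})=0$. The only dependent triples are now those of the form $U_j,U^*,U_j$. By \eqref{gen}, each is repaired by rotating the first copy of $U_j$ about its two neighbours.

A $(j-1,j+1)$-move changes no joint other than $U_j$. A $(j,j+1)$-move changes no free piece other than $\gamma_jW_2$. Given $E$ and six free pieces, treat them in turn, the joints first. By \eqref{gen} each can be made independent of $E$ and of the pieces treated before it. Do this for all choices of $E$ and of the pieces.

Finally let $j\le l-3$. The joints $U_j,\dots,U_{j+3}$ are independent. Hence the Lie algebras of $\SO((U_j+U_{j+s})^\perp)$, for $s=1,2,3$, span that of $\SO(U_j^\perp)$. So successive $(j,j+s)$-moves take $z_j$ to a dense subset of a neighbourhood of $z_j$, and we can move it into $O_i$. For $j>l-3$ reverse the chain.
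\end{proof}

\subsection{A lemma on convex sets}
Let $\pi_A$ denote the nearest point projection to a closed convex set $A\subset\bH^n$. The following is a standard local-to-global principle.

\begin{lem}\label{convex}
There is a constant $R_0$ with the following property. Let $X_0,\dots,X_l$ be closed convex sets, $l\ge2$, and write $\pi_j=\pi_{X_j}$. If $d(\pi_jX_{j-1},\pi_jX_{j+1})\ge R_0$ for $0<j<l$, then $d(X_0,X_l)\ge1$.
\end{lem}
\begin{proof}
Choose $R_0\ge2$ so that a segment whose ends have projections to a convex set at least $R_0-1$ apart passes within distance $1$ of that set. We claim that $\pi_jX_0$ lies in the $1$-neighbourhood of $\pi_jX_{j-1}$. This is trivial for $j=1$. Assume it for some $j<l$, and let $x\in X_0$. Then the segment $[x,\pi_{j+1}x]$ contains a point $x'$ within distance $1$ of $X_j$. As $\pi_{j+1}x'=\pi_{j+1}x$ and projections do not increase distances, the claim holds for $j+1$. Finally, $d(X_0,X_l)\ge d(\pi_{l-1}X_0,\pi_{l-1}X_l)\ge R_0-1$.
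\end{proof}

\section{A Kleinian group with the finite quotients of a Kazhdan group - proof of Theorem \ref{main}}

\subsection{A presentation by polygons}
Choose $\tau\in H$ with $q(\tau)=u$, and generators $\kappa_1,\dots,\kappa_r$ of $\ker q$. Put $\kappa_0=1$ and $u_s=\tau^e\kappa_s\tau^e$. As $H$ is torsion-free and hyperbolic, no $\kappa_s$ sends the attracting point of $\tau$ to its repelling point. So we can fix $e$ so large that all positive words in $u_0,\dots,u_r$ trace uniform quasigeodesics. From now on a \emph{positive word} means such a word. We write $\beta_g\subset H$ for the set of prefixes of a positive word $g$, including $1$ and $g$, and put $\beta_1=\{1\}$.

The group $\langle u_0,\dots,u_r\rangle$ contains $\ker q$. A positive word of length $j$ maps to $u^{2ej}$, and the cosets $P_iu^{2ej}$ are distinct. Since $F_i$ is quasiconvex, it follows that
\begin{equation}\label{ray}
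\text{no limit of positive words, or of their inverses, lies in }\partial F_0\cup\partial F_1.
\end{equation}

A \emph{polygon} is a chain $1=\gamma_0,\dots,\gamma_l=g$ with the following properties. Its length $l$ is even and its letters are transverse. The element $g$ is trivial or a positive word, so that the members may be indexed modulo $l$. The limit sets $\gamma_j\partial H$ of non-consecutive members are disjoint. The polygon is \emph{closed} if $g=1$. Its \emph{relation} is $z_1\cdots z_l=g$.

Because all relations have even length, it is convenient to work in $\wt\Gamma=\Gamma\times\bZ/2$. We regard a letter $z$ as the element $(z,\bar1)$ and $H$ as $H\times\{\bar0\}$. The group $\wt\Gamma$ acts on $\bH^n$ through $\Gamma$.

\begin{prop}\label{poly}
There are a finite alphabet $\cA$ of transverse letters, finitely many closed polygons, a polygon $\Pi_g$ for every non-empty positive word $g$, and a constant $\delta$, such that all these polygons have letters in $\cA^{\pm1}$ and:
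\begin{enumerate}
\item[(a)] the relations of the closed polygons present $\wt\Gamma$ on the generators $\cA$;
\item[(b)] $\Pi_g$ ends at $g$, and its first letter has type $0$;
\item[(c)] if $z\in\cA^{\pm1}$ has type $i$, then $\pi_X(zX)$ lies within $\delta$ of $F_io$;
\item[(d)] if $j,j'\in\{0,\dots,l-1\}$ index distinct non-consecutive members of one of these polygons, then $\pi_{\gamma_jX}(\gamma_{j'}X)$ lies within $\delta$ of $\gamma_jo$ when $j\neq0$, and within $\delta$ of $\beta_go$ when $j=0$.
\end{enumerate}
\end{prop}
It is essential that $\cA$ and $\delta$ do not depend on $g$.

\begin{proof}
\emph{Step 1: basic chains.} Choose a rational isotropic $\nu_i\in W_i$ outside $\partial F_i$. Choose independent translations $b_i,c_i\in\Gamma$ at $\nu_i$ which act trivially on $W_i^\perp$. They commute with $Z_i$. Let $S_i$ be a finite symmetric set of small generators of $Z_i$. Call the elements
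$$u_0,\dots,u_r,\qquad b_i^{\pm1},\qquad c_i^{\pm1},\qquad c_is\quad(s\in S_i)$$
\emph{steps}. Let $\cE_0=\{V+\im(s-1):s\in S_0\cup S_1\}$. By Zariski density, choose $\theta\in\Gamma$ with $\theta V\cap E=0$ for all $E\in\cE_0$. Using Lemma \ref{chain}, choose in succession:
\begin{itemize}
\item for each step $a$, a chain from $\theta$ to $a\theta$, with first type $0$ and last type $1$;
\item two \emph{entrance} chains from $1$ to $\theta$, with last type $1$, one for each first type;
\item two \emph{exit} chains from $\theta$ to $1$, with first type $0$, one for each last type.
\end{itemize}
Call their members \emph{basic members}. Call their free pieces, together with $\theta W_0,\theta W_1,\theta W_2$, \emph{basic pieces}. We make the choices so that any six basic pieces are independent modulo each $E\in\cE_0$.

A \emph{route} is a sequence of positions $a_0,\dots,a_t\in\Gamma$ in which each $a_{j-1}^{-1}a_j$ is a step. It gives a chain from $a_0$ to $a_t$ through $a_0\theta,\dots,a_t\theta$, made of translates of an entrance chain, of step chains and of an exit chain. We claim:

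\smallskip
($*$) \emph{Consider a stretch of a route whose positions act trivially modulo some $E\in\cE_0$. Assume that an end of the route, if it belongs to the stretch, preserves $V$. Assume that for two different indices of the stretch, $a_j^{-1}a_{j'}$ fixes no isotropic vector outside $E$. Then two non-consecutive members along the stretch have no common non-zero isotropic vector, unless each is an end member of the chain or next to one. In that case their common vectors lie in $V$.}
\smallskip

Indeed, each member is the direct sum of a subspace of $V$ and of at most three translates of distinct basic pieces. The subspace of $V$ is non-zero only for the end members and their neighbours. Let $x\ne0$ be a common isotropic vector. Reducing modulo $E$ shows that its component in a basic piece vanishes unless that piece occurs in both members. If no piece occurs in both, we are in the exceptional case.

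Otherwise a basic piece occurs in both, with different translates, since the members are not consecutive. The free pieces of the entrance and exit chains are used only once, so neither member has a summand in $V$. Either the two members are translates of one basic member, or they share exactly one basic piece. This member or piece meets $E$ trivially. In both cases $x=a_jy=a_{j'}y$ for some isotropic $y\notin E$ and $j\ne j'$. This contradiction proves ($*$).

\emph{Step 2: the polygons $\Pi_g$.} Take the route formed by the prefixes of $g$, with first type $0$ and last type $1$. Non-trivial elements of $H$ are loxodromic and act trivially modulo $V$. So ($*$) applies to the whole route. The only pair left is that of members $1$ and $l-1$. By \eqref{near} their limit sets can meet only in $\partial F_0\cap g\partial F_1$, which is empty. This gives $\Pi_g$.

\emph{Step 3: generic letters.} We show that there is a dense open set $O_i\subset\SO(W_i^\perp)$ such that every $z\in Z_i\cap O_i$ is the first letter of a closed polygon whose other letters come from the chains of Step 1. We drop the index $i$ from $\nu_i,b_i,c_i$.

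We use a route from $z$ to $1$ in $Z_i\times\langle b,c\rangle$, with first and last type $1-i$. The basic members involved, other than $V$, meet $W_i$ trivially. Also $\nu\notin\partial H$. So their limit sets are bounded in the Euclidean space $\partial\bH^n\smallsetminus\{\nu\}$. The group $Z_i$ preserves the orthogonal projection to $\partial W_i\smallsetminus\{\nu\}$. Hence there is $d_0$, independent of $z$ and of the route, such that two members have disjoint limit sets whenever their positions are more than $d_0$ apart in $\langle b,c\rangle\cong\bZ^2$.

Fix $M$ much larger than $d_0$. Starting at $z$, take $M$ steps $b$. Then take steps $c$ and $cs$, where the elements $s\in S_i$ used multiply to $z^{-1}$, and each step $cs$ is preceded and followed by $M$ steps $c$. Then take $M$ steps $b^{-1}$, and return to $1$ by steps $c^{-1}$. In $\bZ^2$ this route goes once around a large rectangle.

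Two positions within $d_0$ of each other are therefore of one of two kinds. They may lie on a stretch which contains at most one step $cs$ or one end, but not both. After translation by one of its positions, ($*$) applies to such a stretch. Or they lie near the two ends. Then the members are $zb^jV'$ and $c^{j'}V''$, with $V',V''$ basic and $j,j'$ bounded independently of $z$. By \eqref{gen}, for $z$ in a dense open set $O_i$ these finitely many pairs all meet trivially, except that $zV\cap V=W_i$. This proves the assertion.

\emph{Step 4: the presentation.} Let $\cA_0$ consist of the letters of Step 1 and of finitely many more transverse letters, so that $\cA_0$ generates $\wt\Gamma$. This is possible by Lemma \ref{chain}. Arithmetic groups are finitely presented, so $\wt\Gamma$ has a finite presentation on $\cA_0$.

Let $z_1\cdots z_l$ be one of its relators, with partial products $\gamma_j\in\Gamma$. Here $l$ is even, indices are taken modulo $l$, and the types need not alternate. Choose $\omega\in\Gamma$ with $\omega V\cap(\gamma_{j-1}V+\gamma_jV)=0$ for all $j$. By Lemma \ref{chain}, choose in succession chains $C_j^i$ from $\omega$ to $\gamma_j$, with last type $i$, first type $i+j\bmod2$, and letters in $O_0,O_1$. We require any six free pieces of these chains to be independent modulo each $\omega V+\gamma_{j-1}V+\gamma_jV$.

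If $z_j$ has type $i$, then the types alternate cyclically in the closed chains
$$C_j^0(C_j^1)^{-1}\qquad\text{and}\qquad C_{j-1}^{1-i}\,z_j\,(C_j^{1-i})^{-1}.$$
Their non-consecutive members meet trivially, by independence and the transversality of $z_j$. So, translated by $\omega^{-1}$, they are closed polygons. Their relations imply $z_1\cdots z_l=1$.

Let $\cA$ be $\cA_0$ together with a new symbol for each letter of each $C_j^i$. Take the closed polygons just constructed and, for each new symbol, the polygon of Step 3. The latter expresses the new symbol as a word in $\cA_0$. This proves (a).

\emph{Step 5: projections.} Let $z$ be transverse of type $i$. The set $X\cap zX$ is non-empty, since it contains the convex hull of $\partial F_i$. A segment from $x\in zX$ to a point of this set lies in $zX$ and passes uniformly close to $\pi_X(x)$. So $\pi_X(x)$ is at bounded distance from $\bH(zV)$. Since $V\cap zV=W_i$, it is at bounded distance from $\bH(W_i)$. Now \eqref{near} gives (c).

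Convex sets with disjoint ideal boundaries have bounded projections to each other. This gives (d) for the finitely many closed polygons. In $\Pi_g$, each $\gamma_j$ has the form $p\eta$, with $p\in\beta_g$ and $\eta$ in a finite set independent of $g$. Since $\pi_X(p\eta X)=p\,\pi_X(\eta X)$, we get (d) for $j=0$. The case $j'=0$ is similar.

In the remaining case we must bound $\pi_{\eta X}(h\eta'X)$, where $h=p^{-1}p'$ is a positive word or the inverse of one. It suffices to treat a sequence with $\eta,\eta'$ fixed, $ho\to\xi\in\partial H$ and $h^{-1}o\to\xi'\in\partial H$. The set $\eta\partial H\cap\partial H$ is empty, $\partial F_0$ or $\partial F_1$, and the same holds for $\eta'$. By \eqref{ray}, $\xi\notin\eta\partial H$ and $\xi'\notin\eta'\partial H$. So the sets $h\eta'X$ converge to the point $\xi$, and their projections converge to a point of $\eta X$. This proves (d).
\end{proof}

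\subsection{The construction of the group}
Put $R=R_0+2\delta$ and $\Sigma=\{h\in H:d(o,ho)\le R\}$. Choose $L$ such that
\begin{equation}\label{L}
u^{2ej}\notin P_0q(\Sigma)\cup P_1q(\Sigma)\qquad\text{for }|j|>L.
\end{equation}
Let $\Sigma'$ be the finite set of products $whw'$, where $h\in\Sigma$ and $w,w'$ have length at most $L$ in the $u_s^{\pm1}$.

\begin{lem}\label{deep}
There is a finite-index subgroup $H'<H$ such that, with $F_i'=F_i\cap H'$:
\begin{enumerate}
\item[(a)] no non-trivial element of $H'$ is conjugate in $H$ to an element of $\Sigma'$;
\item[(b)] $H'\cap F_i\Sigma'F_j=F_i'F_j'$ for $i,j\in\{0,1\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a finite-index normal subgroup $H_1$ which contains no non-trivial element of $\Sigma'$, and no syllable of an element of $\Sigma'\cap J$, with respect to $J=F_0*F_1$. Let $F_i'=F_i\cap H_1$ and $J'=F_0'*F_1'$. Comparing normal forms gives
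$$J'\cap F_i\Sigma'F_j=J'\cap F_i(\Sigma'\cap J)F_j=F_i'F_j'.$$
Each $F_i\Sigma'F_j$ is a finite union of double cosets $F_i'xF_j'$. As $J'$ is separable, some finite-index $H'$ with $J'\le H'\le H_1$ excludes all the representatives $x\notin J'$.
\end{proof}

Let $K'=H'\cap\ker q$. It is finitely generated, and $q(H')=Q$, $q(F_i')=P_i$. The Schreier graph of $H'\cap\langle u_0,\dots,u_r\rangle$ in $\langle u_0,\dots,u_r\rangle$ is finite and strongly connected. So its fundamental group is generated by directed loops. Hence there is a finite set $\cG\subset H'$ of non-empty positive words with $K'\le\langle\cG\rangle$. From now on we use only the closed polygons of Proposition \ref{poly} and the polygons $\Pi_g$ with $g\in\cG$.

Choose a finite set $\Sigma_1\supset\Sigma$ in $H$ such that every point of $F_i\Sigma$ is carried into $F_i'$ by right multiplication by an element of $\Sigma_1$. Call a syllable of an element of $q(\Sigma_1)\cap B$ a \emph{short syllable}. To each occurrence of a letter of type $i$ in a polygon, assign an element of $P_i$. Do this so that for the elements $a,a'$ of two different occurrences of the same type, $a^{-1}a'$ is neither trivial nor a short syllable.

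We build a set $\Theta$ with a partial right action of $B$. For each symbol $z\in\cA^{\pm1}$ of type $i$, take a free $P_i$-orbit $\Theta_z=\{z\}\times P_i$. For each polygon, with relation $z_1\cdots z_l=g$ and assigned elements $a_1,\dots,a_l$, do the following:
\begin{itemize}
\item for $1\le j<l$, identify $(z_j^{-1},a_j)$ with $(z_{j+1},a_{j+1})$;
\item if $g=1$, identify $(z_1,a_1)$ with $(z_l^{-1},a_l)$;
\item if $g\ne1$, join $(z_1,a_1)$ to $(z_l^{-1},a_l)$ by a new path of $u$-edges reading $q(g)$.
\end{itemize}
Call the points $(z_j^{\pm1},a_j)$ \emph{marked}. Finally, make $\Theta$ connected by joining distinct unmarked points with auxiliary paths of $u$-edges, each longer than every short syllable.

Complete $\Theta$ freely to a transitive $B$-set $C\backslash B$, by repeatedly adding free orbits of the three factors where they are missing or incomplete. The group $C$ is finitely generated, since only finitely many identifications and paths were used. What is added is tree-like. So if $b\in B$ carries a point of $\Theta$ into $\Theta$, then the normal form of $b$ traces a path in $\Theta$.

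The marked points and the points of the $u$-paths are finite in number; write them as $Cx$ with $x$ in a finite subset of $B$. Apply Lemma \ref{Q}, taking for $\Omega$ the set of all $(xq(h))^{-1}$ with $h\in\Sigma_1$ and $q(h)\notin B$. We obtain $C^+$ with $\Theta\subset C\backslash B\subset C^+\backslash Q$, and:
\begin{equation}\label{stay}
\parbox{0.85\textwidth}{If $h\in\Sigma_1$ carries a marked point, or a point of a $u$-path, into $\Theta$, then $q(h)\in B$.}
\end{equation}
Put $N=H'\cap q^{-1}(C^+)$. This group is finitely generated, and $N\backslash H'=C^+\backslash Q$. By Lemma \ref{PT}, $\wh N\to\wh{H'}$ is an isomorphism.

For $z\in\cA^{\pm1}$ choose $y_z\in H'$ representing the point $(z,1)$. Define
$$\lambda_z=y_z\,z\,y_{z^{-1}}^{-1},\qquad \wt\Lambda=\langle N,\ \lambda_z\ (z\in\cA)\rangle<\wt\Gamma .$$
This group is finitely generated, and $\lambda_{z^{-1}}=\lambda_z^{-1}$. If $z$ has type $i$, then $\Theta_z$ is a free $P_i$-orbit and $z$ commutes with $F_i$. So
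\begin{equation}\label{edge}
\begin{gathered}
N\cap y_zF_i'y_z^{-1}=y_z(F_i'\cap K')y_z^{-1},\\
(y_zfy_z^{-1})\lambda_z=\lambda_z(y_{z^{-1}}fy_{z^{-1}}^{-1})\qquad(f\in F_i'\cap K').
\end{gathered}
\end{equation}
For each polygon, lift $a_j\in P_i$ to $f_j\in F_i'$. By the construction of $\Theta$, the elements
$$n_j=y_{z_j^{-1}}f_jf_{j+1}^{-1}y_{z_{j+1}}^{-1}\quad(1\le j<l),\qquad n_l=y_{z_l^{-1}}f_l\,g^{-1}f_1^{-1}y_{z_1}^{-1}$$
belong to $N$. Put $\mu_0=1$ and $\mu_j=\lambda_{z_1}n_1\cdots n_{j-1}\lambda_{z_j}$. Since $f_j$ commutes with $z_j$, induction gives
\begin{equation}\label{frame}
\mu_j\,y_{z_j^{-1}}f_j=y_{z_1}f_1\,z_1\cdots z_j\qquad(1\le j\le l).
\end{equation}
For $j=l$ this says that
\begin{equation}\label{rel}
\lambda_{z_1}n_1\cdots\lambda_{z_l}n_l=1.
\end{equation}

\subsection{The profinite completion}
\begin{prop}\label{prof}
The inclusion $\wt\Lambda\to\wt\Gamma$ induces an isomorphism of profinite completions.
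\end{prop}
\begin{proof}
Let $\Phi$ be the profinite completion of $\wt\Lambda$. Since $\wh N=\wh{H'}$, the map $N\to\Phi$ extends to a homomorphism $\iota:H'\to\Phi$. Put
$$\bar z=\iota(y_z)^{-1}\lambda_z\,\iota(y_{z^{-1}})\in\Phi.$$
Let $z$ have type $i$. By \eqref{edge}, $\bar z$ commutes with $\iota(F_i'\cap K')$. The subgroup $F_i'\cap K'$ is profinitely dense in $F_i'$, because $P_i$ has no finite quotients. So $\bar z$ commutes with $\iota(F_i')$. Substituting in \eqref{rel} and cancelling, we get
$$\bar z_1\cdots\bar z_l=\iota(g)$$
for each of our polygons.

By the closed polygons, $z\mapsto\bar z$ defines a homomorphism $\sigma:\wt\Gamma\to\Phi$. By the polygons $\Pi_g$, it agrees with $\iota$ on $\cG$, and hence on $K'$. As $K'$ is profinitely dense in $H'$, it agrees with $\iota$ on $H'$. Therefore $\sigma$ is the canonical map on $N$ and on every $\lambda_z$. So the continuous extension of $\sigma$ is a left inverse of the map induced by the inclusion.

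That induced map is also onto. By density of $N$ it sends $\iota(h)$ to $h$ for every $h\in H'$, and so it sends $\bar z$ to $z$.
\end{proof}

\subsection{Discreteness}
We first describe the places at which other translates of $X$ are attached to $X$.

A \emph{port} is a coset $xF_i'$ with $x\in Ny_z$, where $z\in\cA^{\pm1}$ has type $i$. Its \emph{support} is $xF_io$. A \emph{corner} is a pair $(x,g)$ obtained from one of our polygons as follows. Either $x\in Ny_{z_j^{-1}}f_j$ with $1\le j<l$ and $g=1$, or $x\in Ny_{z_1}f_1$ and $g$ is the end of the polygon. Its \emph{support} is $x\beta_go$. The cosets $xF_0'$ and $xgF_1'$ are ports, which we call the ports of the corner.

Under $H\to C^+\backslash Q$, a port maps onto some $\Theta_z$. For a corner, $x\beta_g$ maps onto a marked point, or onto a $u$-path between two marked points. These images determine the $N$-orbit of the port or corner.

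\begin{lem}\label{sep}
Suppose that two ports or corners have supports at distance at most $R$. Then they are equal, or they are a corner and one of its ports, or they are the two ports of a corner.
\end{lem}
\begin{proof}
Consider two ports $xF_i'$ and $x'F_j'$. Then $x^{-1}x'\in H'\cap F_i\Sigma F_j$. By Lemma \ref{deep}(b), the ports have a common element $x''$. If $i=j$ they are equal. Otherwise the image of $x''$ in $\Theta$ is one of the identified points, so $(x'',1)$ is a corner with these two ports.

Now consider a corner $(x,g)$ and a second port or corner. There are $p\in\beta_g$ and $h\in\Sigma_1$ such that $xph$ belongs to the second port, or to the set $x'\beta_{g'}$ of the second corner. By \eqref{stay}, $q(h)\in B$, and its normal form traces a path in $\Theta$. A short syllable cannot join two marked points of one $\Theta_z$, nor traverse an auxiliary path. So the path stays in the image of
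$$T=xF_0'\cup x\beta_g\cup xgF_1'.$$
It follows that $q(xph)\in q(T)$, and that the second object is a translate, by some $y\in N$, of $(x,g)$ or of one of its ports. The elements $q(xph)$ and $q(y^{-1}xph)$ of $q(T)$ have the same image in $\Theta$. Since $q(T)$ injects into $\Theta$, we get $q(y)=1$. Thus $w=x^{-1}yx\in K'$. We now use the bound $R$ again, with prefixes $p,p'\in\beta_g$ realizing it.

If the second object is $(yx,g)$, then $p^{-1}wp'\in\Sigma$. Applying $q$ and \eqref{L}, we see that the lengths of $p,p'$ differ by at most $L$. Hence $p^{-1}wp\in\Sigma'$, and $w=1$ by Lemma \ref{deep}(a).

If it is $yxF_0'$, then $p\in wF_0\Sigma$. By \eqref{L}, $p$ has length at most $L$. Hence $w\in H'\cap\Sigma'F_0=F_0'$, and the port is $xF_0'$.

If it is $yxgF_1'$, apply the same argument to $g^{-1}p$ and $g^{-1}wg$.
\end{proof}

\begin{prop}\label{disc}
The group $\wt\Lambda$ acts properly on $\bH^n$.
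\end{prop}
\begin{proof}
To each \emph{vertex} $\mu N\in\wt\Lambda/N$ attach the convex set $\mu X$. A \emph{cell} is a $\wt\Lambda$-translate of a pair $\{N,\lambda_zN\}$, or of a set $\{\mu_0N,\dots,\mu_{l-1}N\}$ coming from a polygon. Join two vertices if they lie in a common cell. This gives a connected $\wt\Lambda$-invariant graph. By \eqref{frame}, the convex sets of a polygonal cell form a translate of $\gamma_0X,\dots,\gamma_{l-1}X$.

We describe the neighbours of $N$. A port $yy_zF_i'$, with $y\in N$, determines the neighbour $y\lambda_zN$. This is well defined by \eqref{edge}. Its convex set $yy_zzX$ projects to $X$ within $\delta$ of the support of the port, by Proposition \ref{poly}(c).

A corner determines a polygonal cell containing $N$. If $x=yy_{z_j^{-1}}f_j$, this is the translate of $\{\mu_0N,\dots,\mu_{l-1}N\}$ by $y\mu_j^{-1}$. If $x=yy_{z_1}f_1$, it is the translate by $y$. All polygonal cells containing $N$ arise in this way. The two vertices next to $N$ in the cell are those determined by the ports of the corner. The convex sets of the other vertices project to $X$ within $\delta$ of the support of the corner, by \eqref{frame} and Proposition \ref{poly}(d).

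So we can assign to each neighbour of $N$ a port or corner whose support is within $\delta$ of every point of its projection. If the supports assigned to two neighbours are within $R$ of each other, then by Lemma \ref{sep} the neighbours are equal or lie in a common cell.

Take a shortest path in the graph. At an interior vertex, the preceding and following vertices are neither equal nor in a common cell. So their projections are at least $R-2\delta=R_0$ apart. By Lemma \ref{convex}, $d(X,\mu X)\ge1$ whenever $\mu N$ is at distance at least $2$ from $N$.

Now suppose that $d(o,\mu o)<1$. Then $\mu N=N$, or $\mu N$ is a neighbour whose assigned support passes within $\delta+1$ of $o$. There are finitely many such ports and corners, and each determines finitely many vertices. So $\mu$ lies in one of finitely many cosets of $N$. As $N$ acts properly, there are finitely many such $\mu$.
\end{proof}

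\subsection{The Kazhdan group}
By \cite[Lemma 2]{Aka}, a sum of four squares is equivalent to its negative over $\bZ_p$, for every prime $p$. Since $4$ divides $m$, the forms $f_-$ and $-f_+$ are equivalent over the integers of every non-archimedean completion of $k$. So $\Spin(f_-)$ and $\Spin(f_+)$ have isomorphic groups of finite adelic points.

Both forms have Witt index $m$ at the second real place. Hence both spin groups satisfy strong approximation, and both have finite congruence kernel by Kneser \cite{Kn}. As in \cite[\S3]{Aka}, their arithmetic subgroups have finite-index subgroups with isomorphic profinite completions. Shrinking these, we may assume that they are torsion-free and map isomorphically onto finite-index subgroups $\Gamma_0<\Gamma$ and $\Delta<\SO(f_+,\cO_k)$.

The form $f_+$ is definite at the first real place and has signature $(m+1,m)$ at the second. So $\Delta$ is a cocompact lattice in $\SO(m+1,m)$, and it has property (T).

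Put $\Lambda=\wt\Lambda\cap(\Gamma_0\times\{\bar0\})$. It has finite index in $\wt\Lambda$, so it is finitely generated. It is torsion-free, and it is discrete by Proposition \ref{disc}. The isomorphism of Proposition \ref{prof} restricts to an isomorphism $\wh\Lambda\to\wh{\Gamma_0}$, and $\wh{\Gamma_0}\cong\wh\Delta$. Theorem \ref{main} is proved. \qed

\subsection{Remarks}
By Grothendieck's theorem \cite{Gr} and Theorem \ref{main}(2), every finite-dimensional representation of $\Lambda$ over a commutative ring extends uniquely to $\Gamma_0$. So finite-dimensional representations, like finite quotients, do not separate this Kleinian group from a lattice of higher rank.

The constant $m_0$ comes from separability arguments, and we have not estimated it. The subgroups $F_i'\cap K'$ along which we glue are infinitely generated. We do not know whether there is a finitely presented or a convex cocompact example, and the construction says nothing about lattices in $\SO(n,1)$. It also does not apply as it stands to Aka's groups $\Spin(1,n)(\cO_k)$, for which the groups $Z_i$ would be finite.

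\begin{thebibliography}{CLRS}
\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem[Aka]{Aka} M. Aka, \emph{Profinite completions and Kazhdan's property (T)}, Groups Geom. Dyn. 6 (2012).
\bibitem[BL]{BL} H. Bass and A. Lubotzky, \emph{Nonarithmetic superrigid groups: counterexamples to Platonov's conjecture}, Ann. of Math. 151 (2000).
\bibitem[BK]{BK} A. Baumann and H. Kammeyer, \emph{Congruence rigidity of algebraic groups}, arXiv:2605.03107.
\bibitem[Br]{Br} M. R. Bridson, \emph{The homology of groups, profinite completions, and echoes of Gilbert Baumslag}, arXiv:1907.08072.
\bibitem[BG]{BG} M. R. Bridson and F. Grunewald, \emph{Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. 160 (2004).
\bibitem[CLRS]{CLRS} T. Cheetham-West, A. Lubotzky, A. W. Reid and R. Spitler, \emph{Property FA is not a profinite property}, Groups Geom. Dyn. 19 (2025).
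\bibitem[FF]{FF} F. Fournier-Facio, \emph{Profinite isomorphisms, stable commutator length, and fixed point properties}, arXiv:2603.12095.
\bibitem[Gr]{Gr} A. Grothendieck, \emph{Repr\'esentations lin\'eaires et compactification profinie des groupes discrets}, Manuscripta Math. 2 (1970).
\bibitem[Ha]{Ha} F. Haglund, \emph{Commensurability and separability of quasiconvex subgroups}, Algebr. Geom. Topol. 6 (2006).
\bibitem[HW]{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem[Hr]{Hr} G. C. Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. 10 (2010).
\bibitem[Ka]{Ka} M. Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005).
\bibitem[KS]{KS} S. Kionke and E. Schesler, \emph{Amenability and profinite completions of finitely generated groups}, Groups Geom. Dyn. 17 (2023).
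\bibitem[Kn]{Kn} M. Kneser, \emph{Normalteiler ganzzahliger Spingruppen}, J. Reine Angew. Math. 311/312 (1979).
\bibitem[Ma]{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[MS]{MS} D. B. McReynolds and R. Spitler, \emph{Linear representations and profinite completions, II}, arXiv:2612.34979.
\bibitem[Mi]{Mi} A. Minasyan, \emph{Separable subsets of GFERF negatively curved groups}, J. Algebra 304 (2006).
\bibitem[PT]{PT} V. P. Platonov and O. I. Tavgen$'$, \emph{Grothendieck's problem on profinite completions and representations of groups}, K-Theory 4 (1990).
\bibitem[Ri]{Ri} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).
\bibitem[Ve]{Ve} T. N. Venkataramana, \emph{On systems of generators of arithmetic subgroups of higher rank groups}, Pacific J. Math. 166 (1994).
\bibitem[Vi]{Vi} E. B. Vinberg, \emph{Discrete linear groups generated by reflections}, Math. USSR-Izv. 5 (1971).
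\bibitem[Wi]{Wi} D. T. Wise, \emph{Incoherent negatively curved groups}, Proc. Amer. Math. Soc. 126 (1998).
\end{thebibliography}
\end{document}
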